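\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\He}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Resolutions of determinantal ideals depend on the characteristic
at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that, for every prime $p$ and every $t\ge2$, the ideal of $t\times t$
minors of a large generic matrix has different Betti numbers in
characteristics $p$ and $0$. For $t=2$ and $p$ odd we determine where each row
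of the Betti table begins. We also show that every prime occurs as torsion in
the homology of chessboard complexes, and every odd prime in the homology of
matching complexes.
\end{abstract}

\section*{Introduction}

Determinantal ideals lie at the origin of the characteristic-free
representation theory of the general linear group. Let $S$ be the polynomial
ring in the entries of a generic $m\times n$ matrix, and let $I_t$ be the ideal
of its $t\times t$ minors. In characteristic zero the minimal free resolution
of $S/I_t$ was found by Lascoux~\cite{lascoux}. Akin, Buchsbaum, and
Weyman~\cite{abw2} developed Schur and Weyl functors over arbitrary rings with a
view to constructing such resolutions universally, that is, over the integers.

Their programme led to the problem of resolving Weyl modules by divided powers,
which Santana and Yudin~\cite{sy} solved for all partitions. The resolutions
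in~\cite{sy} are universal, though in general not minimal, and the Schur functor
takes them to complexes of permutation modules for the symmetric group. Here we
return to determinantal ideals, where minimality is required, and we study the
question through complexes of this kind.

A universal minimal resolution of $S/I_t$ exists if $t\ge\min(m,n)-2$
(see~\cite{en,abw1,hashimoto2}). Hashimoto~\cite{hashimoto} proved that there is
none if $2\le t\le\min(m,n)-3$, because the third Betti number increases in
characteristic $3$. This leaves open whether Lascoux's Betti numbers are correct
away from a few small primes. To our knowledge, $3$ is the only prime known to
be exceptional for generic matrices.

The same question has been studied in topology. The \emph{chessboard complex}
$M_{m,n}$ and the \emph{matching complex} $M_n$ are the simplicial complexes of
matchings in the complete bipartite graph $K_{m,n}$ and in the complete graph
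$K_n$. Their homology is the multilinear part of the syzygies of the
$2\times2$ minors of a generic, respectively symmetric, matrix~\cite{rr}. It is
known rationally~\cite{bouc,fh}. A connectivity bound was given in~\cite{blvz},
and Shareshian and Wachs~\cite{sw}, extending work of Bouc, showed that it is
sharp by finding $3$-torsion. Andersen~\cite{andersen} found that the Betti
numbers of a symmetric determinantal ideal change in characteristic $5$.
Jonsson~\cite{jonsson1,jonsson2} detected torsion of orders $5$, $7$, $11$ and
$13$ in $M_{14}$, $M_{23}$, $M_{47}$ and $M_{62}$, the last three by computer.
His examples suggest that every odd prime occurs.

In Theorem~\ref{everyprime} we show that \emph{every} prime is exceptional for
determinantal ideals, for every $t\ge2$. In Theorem~\ref{betti} we obtain an
exact result for $t=2$ and $p$ odd: for large matrices the least $i$ with
$\Tor_i^S(S/I_2,\K)_{i+\delta}\ne0$ is
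\[
\delta^2\quad\text{if }\delta\le\frac{p-1}2,\qquad\qquad
(p-1)\delta-\frac{(p-1)^2}4\quad\text{if }\delta\ge\frac{p-1}2 .
\]
In characteristic zero it is always $\delta^2$. Corollary~\ref{chesstorsion}
gives torsion of every prime order, including $2$, in chessboard complexes.
Theorem~\ref{matching} is the corresponding exact result for matching
complexes. It implies that $M_{(p^2+6p+1)/4}$ has $p$-torsion for every odd
prime $p$. For $p=3,5,7,11,13$ this gives Bouc's example $M_7$ and the four
examples above.

We start from two known facts. The first is that the Laplacians of these
complexes are given by central elements of the group algebra, as shown by
Friedman and Hanlon~\cite{fh} and by Dong and Wachs~\cite{dw}. The second is the
exact sequence obtained by deleting a vertex, of the kind used
in~\cite{bouc,sw}. We combine them to show that, on homology, $j$-restriction
agrees with an induction functor for all residues $j$ but one. The modular
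branching rules then give both the vanishing and the non-vanishing. To reach the
prime $2$ we deform the chessboard complex over the Hecke algebra and specialize
at a fourth root of unity.

The paper has seven sections. Sections~\ref{comb} and~\ref{branching} contain the
notation and the branching rules. In Section~\ref{complex} we construct the
deformed chessboard complex. Its homology is studied in
Sections~\ref{vanishing} and~\ref{nonvanishing}. The results on determinantal
ideals are proved in Section~\ref{determinantal}, and those on matching
complexes in Section~\ref{matchings}.

\section{Combinatorics}\label{comb}

In this section we fix notation. We grade augmented simplicial chains by the
number of vertices of a simplex. Thus $H_i$ of a simplicial complex means its
reduced homology in dimension $i-1$.

Let $e\ge3$. The node $(s,t)$ of a Young diagram has \emph{content} $t-s$ and
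\emph{residue} $t-s\in\Z/e\Z$. For $1\le a<e$, we call a partition $\lambda$
\emph{$a$-admissible} if it has at most $a$ parts and
$\lambda_1-\lambda_a\le e-a$. Its \emph{beads} are the integers $\lambda_s-s$,
$1\le s\le a$, and the \emph{runner} of a bead is its class modulo $e$. The
beads of an admissible partition lie on distinct runners. Adding a node of
residue $j$ moves a bead from runner $j-1$ to runner $j$. If runner $j-1$ is
occupied and runner $j$ is empty, this move is possible and preserves
admissibility.

For $d,d'\ge0$ we put $s=\max(0,d+d'-e+1)$ and define
\[
f(d,d')=dd'-\lfloor s^2/4\rfloor .
\]
If $d,d'\ge1$ and $h=\lfloor s/2\rfloor$, then
\begin{equation}\label{differences}
f(d,d')-f(d-1,d')=d'-h,\qquad f(d,d')-f(d,d'-1)=d-h,
\end{equation}
and the sum of these two differences is at most $e$. In particular
$f(\delta,\delta)\le(e-1)\delta$.

\section{Hecke algebras and branching rules}\label{branching}

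In this section we recall the branching rules and deduce one consequence of the
Serre relations.

Let $\He_n$ be the Hecke algebra of $\Sigma_n$ over $\Z[q^{\pm1}]$, with
generators $T_i$ satisfying $(T_i-q)(T_i+1)=0$. We write $[c]=(q^c-1)/(q-1)$ and
\[
x_i=\sum_{t<i}q^{t-i}T_{(t,i)},\qquad L_i=1+(q-1)x_i,\qquad
z_n=x_1+\dots+x_n .
\]
Then $L_{i+1}=q^{-1}T_iL_iT_i$, and $z_n$ is central. We will specialize to a
field $\K$ in one of two ways:
\begin{itemize}
\item $\K$ has odd characteristic $p$, $q=1$, and $e=p$;
\item $\K=\mathbb C$, $q=\sqrt{-1}$, and $e=4$.
\end{itemize}
Restriction $E$ and induction $F$ between $\He_{n-1}$ and $\He_n$ decompose as
$\bigoplus_jE_j$ and $\bigoplus_jF_j$, $j\in\Z/e\Z$, according to the
generalized eigenvalue $[j]$ of $x_n$. A \emph{word} of an $\He_n$-module $M$ is
a sequence $(j_1,\dots,j_n)$ with $E_{j_1}\cdots E_{j_n}M\ne0$. For a simple
module $D$, let $\varepsilon_j(D)$ and $\varphi_j(D)$ be the largest powers of
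$E_j$ and $F_j$ that do not kill $D$. We use the following facts
(see~\cite{kbook,gv,cr} for the first two).
\begin{enumerate}
\item[(B1)] The functors $E_j$ and $F_j$ are exact and biadjoint, and
$E_jF_l\cong F_lE_j$ for $j\ne l$. On the Grothendieck group the $E_j$ satisfy
the Serre relations of type $A^{(1)}_{e-1}$. Blocks are labelled by the
multisets of residues of partitions.
\item[(B2)] The difference $\varphi_j(D)-\varepsilon_j(D)$ is the number of
addable minus the number of removable $j$-nodes of any partition in the block of
$D$. If $\varphi_j(D)>0$, then $F_jD$ has simple socle $\tilde f_jD$, and this is
the only simple module $U$ with $D\subset E_jU$. The module $F_jD$ is simple if
$\varphi_j(D)=1$. The minimal polynomial of $z_n$ on $F_jD$ has degree
$\varphi_j(D)$. If $\varepsilon_j(D)=0$, then
$E_jF_jD\cong D^{\oplus\varphi_j(D)}$.
\item[(B3)] Fix $a$. For each $a$-admissible $\lambda$ there is a simple module
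$D(\lambda)$. The module $E_jD(\lambda)$ is $D(\mu)$ if an $a$-admissible
$\mu$ is obtained from $\lambda$ by removing a $j$-node, and is zero otherwise
(see~\cite{wenzl,kcs,mathieu}).
\end{enumerate}

\begin{remark}\label{beads}
Let $\lambda$ be $a$-admissible, and let $o_j\in\{0,1\}$ be the number of its
beads on runner $j$. Then $E_jD(\lambda)\ne0$ exactly when $o_j=1$, $o_{j-1}=0$,
and the bead on runner $j$ is not the integer $-a$. Moreover
\[
\varphi_j(D(\lambda))-\varepsilon_j(D(\lambda))=
\begin{cases}o_{j-1}-o_j+1,&j\equiv-a,\\ o_{j-1}-o_j,&\text{otherwise.}\end{cases}
\]
So if $o_{j-1}=1$ and $o_j=0$, then $\varepsilon_j=0$ and $\tilde f_j$ moves the
bead. In this case $\varphi_j=2$ for $j\equiv-a$, and $\varphi_j=1$ otherwise.
\end{remark}

\begin{proposition}\label{serre}
Let $D$ be a simple $\He_n$-module with $E_jD=0$ for all $j\ne\kappa$. Let
$u,w\ge1$ and $u+w\le e-1$. If $n>uw$, then
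\[
E_{\kappa+u}\cdots E_{\kappa+1}E_\kappa D\ne0\qquad\text{or}\qquad
E_{\kappa-w}\cdots E_{\kappa-1}E_\kappa D\ne0 .
\]
\end{proposition}
\begin{proof}
Suppose both modules are zero. Put $J=\{\kappa-w+1,\dots,\kappa+u-1\}$. The sets
$J\cup\{\kappa+u\}$ and $J\cup\{\kappa-w\}$ are subdiagrams of finite type $A$.
For an interval $[s,t]$ in either of them, let $E_{[s,t]}$ be the corresponding
iterated commutator on the Grothendieck group. By the
Poincar\'e--Birkhoff--Witt theorem, the space $W$ generated from $[D]$ by the
$E_j$, $j\in J$, is generated by the operators $E_{[s,t]}$ with
$\kappa\in[s,t]\subset J$.

The commutator of $E_{\kappa+u}$ with such an operator is $0$ or
$\pm E_{[s,\kappa+u]}$. The latter commutes with all these operators, and
\[
E_{[s,\kappa+u]}[D]=\pm E_s\cdots E_{\kappa-1}\,E_{\kappa+u}\cdots E_\kappa[D]=0 .
\]
Hence $E_{\kappa+u}W=0$. In the same way $E_{\kappa-w}W=0$. The remaining $E_j$
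with $j\notin J$ commute with those indexed by $J$, so they also kill $W$.
Therefore all letters of all words of $D$ lie in $J$.

Thus the block of $D$ misses a residue, and $D$ is the Specht module of an
$e$-core $\lambda$. The contents of $\lambda$ form an interval which maps
injectively to $J$. All removable nodes of $\lambda$ have residue $\kappa$, so
there is only one. Hence $\lambda$ is a rectangle with at most $u$ rows and at
most $w$ columns. This contradicts $n>uw$.
\end{proof}

\section{The chessboard complex}\label{complex}

In this section we deform the chain complex of $M_{m,n}$ and compute its
Laplacian. We work over $\Z[q^{\pm1}]$ until Proposition~\ref{sequences}.

\begin{definition}
For $0\le j\le\min(m,n)$, let $C_j$ be the $(\He_m,\He_n)$-bimodule generated by
an element $g_j$ with relations
\[
T_ig_j=g_jT_i\ \ (i<j),\qquad T_ig_j=qg_j\ \ (j<i<m),\qquad
g_jT_i=-g_j\ \ (j<i<n).
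\]
For $1\le t\le j$ put $\tau_t=T_t\cdots T_{j-1}$ and
$\tau_t^*=q^{t-j}T_{j-1}\cdots T_t$. The complex $C_{m,n}$ has terms $C_j$ and
differential
\[
\partial g_j=\sum_{t=1}^j\tau_t\,g_{j-1}\,\tau_t^* .
\]
\end{definition}

The module $C_j$ is the tensor product over $\He_j$ of two induced modules. It is
free over $\Z[q^{\pm1}]$ of rank $\binom mj\binom njj!$. The map $\partial$ is
well defined because $\sum_t\tau_t\otimes\tau_t^*$ is the Casimir element of the
Frobenius extension $\He_{j-1}\subset\He_j$, and so commutes with $\He_j$. The
terms of $\partial^2g_j$ group into multiples of
$g_{j-2}+q^{-1}T_{j-1}g_{j-2}T_{j-1}$, which is zero.

For $q=1$, send $g_j$ to the oriented simplex $((1,1),\dots,(j,j))$. This
identifies $C_{m,n}$ with the chain complex of $M_{m,n}$, with the action of
$\Sigma_n$ twisted by the sign.

We turn the right action into a left action by the anti-automorphism fixing each
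$T_i$. Elements and functors that refer to $\He_n$ will be marked by a prime.

\begin{proposition}\label{laplacian}
Let $c(m,n)=(qm-n-q[m-n])/(q-1)\in\Z[q^{\pm1}]$. The endomorphism
$qz_m-z'_n+c(m,n)$ of $C_{m,n}$ is null-homotopic.
\end{proposition}
\begin{proof}
Define
\[
\beta_j=\sum_{s=0}^{m-j-1}T_{j+s}\cdots T_{j+1},\qquad
\alpha_j=\sum_{s=0}^{n-j-1}(-q)^{-s}T_{j+1}\cdots T_{j+s},
\]
and $\eta(g_j)=\beta_jg_{j+1}\alpha_j$. These are the coset sums for the
symmetrizer and the antisymmetrizer on the letters after $j$, so $\eta$ is a
bimodule map. We have $\beta_{j-1}=1+\beta_jT_j$ and
$\alpha_{j-1}=1-q^{-1}T_j\alpha_j$. Also $\beta_j$ and $\alpha_j$ commute with
the $\tau_t$ and $\tau_t^*$, $t\le j$. Therefore
\begin{align*}
\eta\partial g_j&=\sum_{t=1}^j\tau_t(1+\beta_jT_j)\,g_j\,(1-q^{-1}T_j\alpha_j)\tau_t^*,\\
\partial\eta g_j&=\beta_jg_j\alpha_j+q^{-1}\sum_{t=1}^j\tau_t\beta_jT_j\,g_j\,T_j\alpha_j\tau_t^* .
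\end{align*}
Now $\sum_t\tau_tT_j\tau_t^*=qx_{j+1}$. Moreover
$\sum_t\tau_t\tau_t^*=L_1+\dots+L_j$, since the left side is the image of the
central element on the right under the inner automorphism $T_i\mapsto T_{j-i}$
of $\He_j$. So $\Delta=\partial\eta+\eta\partial$ satisfies
\[
\Delta g_j=\beta_jg_j\alpha_j+\sum_{i\le j}L_ig_j+q\beta_jx_{j+1}g_j-g_jx_{j+1}\alpha_j .
\]
The recursion for the $L_i$ gives
\[
\beta_jL_{j+1}g_j=\sum_{j<i\le m}L_ig_j,\qquad
g_jL_{j+1}\alpha_j=\sum_{j<i\le n}g_jL_i .
\]
Finally $\beta_jg_j=[m-j]g_j$ and $g_j\alpha_j=q^{1+j-n}[n-j]g_j$. Substituting,
and using $[m-j]-q^{m-n}[n-j]=[m-n]$, we obtain
\[
(q-1)\Delta g_j=q\sum_{i\le m}L_ig_j-\sum_{i\le n}g_jL_i-q[m-n]g_j .
\]
Dividing by $q-1$ gives the result.
\end{proof}

We now specialize to $\K$ and put
\[
H(d,d',i)=H_i(C_{i+d,\,i+d'}),\qquad k=d-d' .
\]
This module is zero if one of $d$, $d'$, $i$ is negative.

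\begin{proposition}\label{sequences}
There are isomorphisms
\begin{align}
E_jH(d,d',i)&\cong F'_{j+1}H(d,d',i-1), & j&\not\equiv k-1,\label{iso1}\\
E'_{j+1}H(d,d',i)&\cong F_jH(d,d',i-1), & j&\not\equiv k,\label{iso2}
\end{align}
and exact sequences
\begin{gather}
F'_kH(d-1,d'-1,i)\to H(d-1,d',i)\to E_{k-1}H(d,d',i)\to F'_kH(d,d',i-1),\label{seq1}\\
F_kH(d-1,d'-1,i)\to H(d,d'-1,i)\to E'_{k+1}H(d,d',i)\to F_kH(d,d',i-1).\label{seq2}
\end{gather}
\end{proposition}
\begin{proof}
The restriction of $C_{m,n}$ to $\He_{m-1}\otimes\He_n$ contains $C_{m-1,n}$. Put
$\sigma_j=T_{m-1}\cdots T_j$ and $\sigma'_j=T_j\cdots T_{n-1}$. By the Mackey
decomposition the quotient is generated in degree $j$ by
$\tilde g_j=\sigma_jg_j\sigma'_j$. This element satisfies the relations of the
generator $g_{j-1}$ of $C_{m-1,n-1}$. Comparing ranks, we see that the quotient
in degree $j$ is the term of degree $j-1$ of $F'C_{m-1,n-1}$. In
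$\partial\tilde g_j$ the summand $t=j$ lies in $C_{m-1,n}$, and the others give
$q^{-1}$ times the differential of $C_{m-1,n-1}$. After rescaling we get an
exact sequence of complexes
\[
0\to C_{m-1,n}\to EC_{m,n}\to F'C_{m-1,n-1}[1]\to0 .
\]
By Proposition~\ref{laplacian}, the central element $qz_{m-1}-z'_n$ acts on the
homology of the three terms as
\[
-c(m-1,n),\qquad -c(m,n)-qx_m,\qquad -c(m-1,n-1)-x'_n,
\]
where the last $x'_n$ is the endomorphism of $F'$. We have
\[
c(m,n)-c(m-1,n-1)=1,\qquad c(m-1,n)-c(m,n)=q[k-1].
\]
Take the generalized eigenspace for $-c(m,n)-q[j]$ in the long exact sequence.
It selects $E_j$ in the second term and $F'_{j+1}$ in the third. It contains the
first term if $j\equiv k-1$, and misses it otherwise. This gives \eqref{iso1}
and \eqref{seq1}.

Exchanging the two sides, we get in the same way
\[
0\to C_{m,n-1}\to E'C_{m,n}\to FC_{m-1,n-1}[1]\to0 .
\]
Now use $qz_m-z'_{n-1}$ and $c(m,n)-c(m,n-1)=[k+1]$ to obtain \eqref{iso2} and
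\eqref{seq2}.
\end{proof}

\section{Vanishing}\label{vanishing}

In this section we bound from below the least $i$ with $H(d,d',i)\ne0$. We
denote it by $I(d,d')$, and put $I(d,d')=\infty$ if there is no such $i$.

\begin{theorem}\label{lower}
For all $d,d'\ge0$ we have $I(d,d')\ge f(d,d')$. If $d,d'\ge1$, then also
\begin{equation}\label{monotone}
I(d,d')\ge I(d-1,d')+1,\qquad I(d,d')\ge I(d,d'-1)+1 .
\end{equation}
\end{theorem}
\begin{proof}
We use induction on $d+d'$. If $dd'=0$ then $f(d,d')\le0$. So let $d,d'\ge1$,
suppose that $i=I(d,d')$ is finite, and write $H=H(d,d',i)$.

By Proposition~\ref{sequences} and the minimality of $i$, we have $E_jH=0$ for
$j\not\equiv k-1$ and $E'_jH=0$ for $j\not\equiv k+1$. Moreover $E_{k-1}H$ is a
quotient of $H(d-1,d',i)$, and $E'_{k+1}H$ is a quotient of $H(d,d'-1,i)$. Let
$D\boxtimes D'$ be a composition factor of $H$. Then $E_{k-1}D$ and $E'_{k+1}D'$
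are non-zero. Primed and unprimed functors commute, so we can apply
\eqref{iso1} repeatedly and obtain the following two statements.
\begin{enumerate}
\item[(i)] Let $1\le u\le e-2$ and $E_{k-1+u}\cdots E_kE_{k-1}D\ne0$. Then
$E_{k-1+u}\cdots E_k$ does not kill $H(d-1,d',i)$. The residue excluded in
\eqref{iso1} for this module is $k-2$. Hence $I(d-1,d')\le i-u$.
\item[(ii)] Let $1\le v\le e-1$ and $E_{k-v}\cdots E_{k-1}D\ne0$. Then
$E_{k-v}\cdots E_{k-1}$ does not kill $H(d,d'-1,i)$. The excluded residue is now
$k$. Hence $I(d,d'-1)\le i-v$.
\end{enumerate}
The case $v=1$ of (ii) is the second inequality in \eqref{monotone}. The first
follows from \eqref{iso2}, since $E'_{k+1}$ does not kill $H(d-1,d',i)$.

Let $u=d'-h$ and $v=d-h$ be the two differences in \eqref{differences}. If
$u\le1$ or $v\le1$, then $i\ge f(d,d')$ by \eqref{monotone} and induction.
Suppose $u,v\ge2$, and recall that $u+v\le e$. We have
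\[
f(d,d')\ge(u+h)(v+h)-h(h+1)\ge uv .
\]
So the degree $m=i+d$ of $D$ satisfies
\[
m>f(d,d'-1)+d\ge f(d,d')\ge u(v-1).
\]
Proposition~\ref{serre}, with $\kappa=k-1$ and $w=v-1$, shows that the
hypothesis of (i) or of (ii) holds. In both cases $i\ge f(d,d')$ by induction.
\end{proof}

\section{Non-vanishing}\label{nonvanishing}

In this section we show that Theorem~\ref{lower} is sharp for $k=0$ and $k=1$, by
constructing simple quotients of the homology.

Put $a=\lceil e/2\rceil$. For an $(a-1)$-admissible partition $\nu$ we shift the
beads to $\nu_s-s-1$. With this convention $F'_{j+1}$ moves a bead from runner
$j-1$ to runner $j$, and the case $\varphi=2$ of Remark~\ref{beads} occurs for
$j\equiv-a$.

\begin{definition}
A \emph{state} at $(d,d',i)$ is a pair formed by an $a$-admissible partition
$\lambda$ and an $(a-1)$-admissible partition $\nu$ such that
$D(\lambda)\boxtimes D(\nu)$ is a quotient of $H(d,d',i)$, and the runners
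occupied by $\lambda$ are those occupied by $\nu$ together with $k-1$. The bead
of $\lambda$ on runner $k-1$ is called \emph{marked}.
\end{definition}

\begin{proposition}\label{moves}
Each of the following moves turns a state at $(d,d',i)$ into a state.
\begin{enumerate}
\item[(a)] An unmarked bead moves to the next runner, if that is empty, and $i$
increases by one.
\item[(b)] If $k=0$, runner $0$ is empty, and $i=f(d+1,d')$, then the marked bead
moves from runner $-1$ to runner $0$, and $d$ increases by one.
\item[(c)] If $k=1$, runner $-1$ is occupied, and $i=f(d,d'+1)$, then the mark
passes from runner $0$ to runner $-1$, and $d'$ increases by one.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $M=H(d,d',i)$, $D=D(\lambda)$ and $D'=D(\nu)$.

(a) Suppose the bead moves to runner $j$. Then $j\not\equiv k-1,k$, so both
\eqref{iso1} and \eqref{iso2} apply to $M'=H(d,d',i+1)$. Let $Z$ and $Z'$ be the
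socles of $F_jD$ and $F'_{j+1}D'$. Let $y$ and $y'$ be the nilpotent parts of the
actions of $z$ and $z'$ on these two modules. We claim that
\[
E_j(\ker y)=E_jZ\cong D,\qquad E'_{j+1}(\ker y')=E'_{j+1}Z'\cong D' .
\]
This is clear if $\varphi_j(D)=1$. If $\varphi_j(D)=2$, then $E_jF_jD$ has length
two, and both $\ker y$ and $\operatorname{im}y$ contain $Z$. This gives the first
equality, and the second is proved in the same way.

For every $\He_{n+1}$-module $X'$, where $n=|\nu|$, adjunction and \eqref{iso1}
give
\[
\Hom(M',F_jD\boxtimes X')\cong\Hom(M,D\boxtimes E'_{j+1}X').
\]
Consider $\mathcal K=\Hom(M',F_jD\boxtimes F'_{j+1}D')$. Taking $X'=\ker y'$ and
$X'=Z'$, we see that the kernel of $y'$ on $\mathcal K$ is
$\Hom(M',F_jD\boxtimes Z')$, and that it is non-zero. By \eqref{iso2}, the kernel
of $y$ on $\mathcal K$ is likewise $\Hom(M',Z\boxtimes F'_{j+1}D')$. But
$qz-z'$ acts on $M'$ by a scalar, so $y'=qy$ on $\mathcal K$. The two kernels
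therefore coincide. A non-zero element of them maps $M'$ onto $Z\boxtimes Z'$.

(b) Apply \eqref{seq1} at $(d+1,d',i)$. Its last term is zero by
Theorem~\ref{lower}. Its first term has no non-zero map to $D\boxtimes D'$,
since $E'_1D'=0$. Hence $D\boxtimes D'$ is a quotient of $E_0H(d+1,d',i)$. By
adjunction there is a non-zero map from $H(d+1,d',i)$ to $F_0D\boxtimes D'$. This
module is simple because $0\not\equiv-a$.

(c) Argue as in (b), using \eqref{seq2} at $(d,d'+1,i)$. Here $E_0D=0$, and
$F'_1D'$ is simple. The functor $F'_1$ moves the bead of $\nu$ from runner $-1$
to runner $0$, which amounts to moving the mark back.
\end{proof}

\begin{theorem}\label{upper}
If $d-d'\in\{0,1\}$, then $I(d,d')=f(d,d')$.
\end{theorem}
\begin{proof}
By \eqref{differences},
\begin{align*}
f(\delta+1,\delta)&=f(\delta,\delta)+\min(\delta,a-1),\\
f(\delta+1,\delta+1)&=f(\delta+1,\delta)+\min(\delta+1,e-a).
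\end{align*}
Put $u=\min(\delta,a-1)$. We construct inductively a state at
$(\delta,\delta,f(\delta,\delta))$ whose unmarked beads lie on the runners
$0,\dots,u-1$ and $-u-2,\dots,-a$. The second list is empty if $u=a-1$. For
$\delta=0$ we take the empty partitions.

Given this state, advance each of the $u$ beads of the first list by one runner,
beginning with the last, and apply move (b). We reach a state at
$(\delta+1,\delta,f(\delta+1,\delta))$. Next we bring an unmarked bead to runner
$-1$. If $\delta<a-1$, we take the bead on runner $-\delta-2$, which needs
$\delta+1$ moves. Otherwise we take the bead on runner $a-1$, which needs $e-a$
moves. In both cases move (c) now applies and gives the required state for
$\delta+1$. Together with Theorem~\ref{lower} this proves the result.
\end{proof}

From now on, to a prime $p$ we associate $e=p$ if $p$ is odd, and $e=4$ if $p=2$.

\begin{corollary}\label{chesstorsion}
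Let $p$ be any prime, $d-d'\in\{0,1\}$, and $i=f(d,d')$. Then
$H_i(M_{i+d,i+d'};\F_p)\ne0$. If $d+d'>e$, the integral homology of
$M_{i+d,i+d'}$ has an element of order $p$.
\end{corollary}
\begin{proof}
For odd $p$ the first statement is Theorem~\ref{upper}. For $p=2$, consider
$C_{m,n}$ over the localization of $\Z[\sqrt{-1}]$ at $1+\sqrt{-1}$, with
$q=\sqrt{-1}$. It is a finite complex of free modules. Over the fraction field it
has homology in degree $i$, by Theorem~\ref{upper}. Hence so does its reduction
to the residue field $\F_2$, where $q=1$.

If $d+d'>e$ then $i<dd'$. Friedman and Hanlon~\cite{fh} proved that
$H_i(M_{i+d,i+d'};\Q)=0$ whenever $i<dd'$. The second statement follows from the
universal coefficient theorem.
\end{proof}

For example, $p=3$ and $d=d'=2$ give the known $3$-torsion in $M_{5,5}$. We also
get $2$-torsion in $M_{8,7}$ and $5$-torsion in $M_{11,11}$.

\section{Determinantal ideals}\label{determinantal}

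In this section $\K$ is a field of characteristic $p$, and we pass from
chessboard complexes to resolutions. We use strict polynomial functors as
in~\cite{fs}, and write $\mathrm{Id}^{(l)}$ for the $l$-th Frobenius twist.

Let $S$ be the symmetric algebra of $V\otimes W$. Then
$S/I_2=\bigoplus_bS^bV\otimes S^bW$. Consider the Koszul complex $K_{m,n}(V,W)$
with terms
\[
\Lambda^j(V\otimes W)\otimes S^{m-j}V\otimes S^{n-j}W .
\]
We have $\Tor_i^S(S/I_2,\K)_n=H_i(K_{n,n})$. If $\dim V\ge m$ and $\dim W\ge n$,
the weight space $(1^m;1^n)$ of $K_{m,n}$ is the chain complex of $M_{m,n}$
(cf.~\cite{rr}). In other words, that complex is the image of $K_{m,n}$ under the
Schur functor in both variables.

\begin{theorem}\label{betti}
Let $p$ be odd, $\delta\ge1$, and $i_0=f(\delta,\delta)$. Thus $i_0=\delta^2$ if
$\delta\le(p-1)/2$, and $i_0=(p-1)\delta-(p-1)^2/4$ otherwise. Then
\[
\Tor_i^S(S/I_2,\K)_{i+\delta}=0\qquad\text{for all }i<i_0 ,
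\]
and $\Tor_{i_0}^S(S/I_2,\K)_{i_0+\delta}\ne0$ if $\dim V,\dim W\ge i_0+\delta$.
\end{theorem}
\begin{proof}
The second statement follows from Corollary~\ref{chesstorsion}. For the first we
prove that the bifunctor $H_i(K_{m,n})$ is zero whenever $i<i_0$ and
$m,n\ge i+\delta$. Take a counterexample with $m+n$ minimal, and then with $i$
minimal. So $H_i$ is the lowest non-zero homology of $K_{m,n}$. Let
$L(\lambda)\boxtimes L(\mu)$ be a simple quotient of it.

If $\lambda$ and $\mu$ are both $p$-restricted, this quotient has a non-zero
weight space $(1^m;1^n)$ by~\cite[\S6.4]{green}. Then $H_i(M_{m,n};\K)\ne0$,
contrary to Theorem~\ref{lower}, since $I(m-i,n-i)\ge I(\delta,\delta)\ge i_0$.

By symmetry we may therefore assume that $\lambda$ is not restricted. Restricted
simple functors embed in tensor powers. So by Steinberg's tensor product theorem
$L(\lambda)$ embeds in $\mathrm{Id}^{(l)}\otimes X$ for some $l\ge1$ and some
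functor $X$. Put $P=p^l$. By the sum--diagonal adjunction there is a non-zero
morphism, in the derived category of trifunctors,
\[
K_{m,n}(V_1\oplus V_2,W)\longrightarrow
V_1^{(l)}\otimes X(V_2)\otimes L(\mu)(W)\,[i].
\]
Filter the part of the source of degree $P$ in $V_1$ by the number $s$ of exterior
factors from $V_1\otimes W$. The subquotients are
\[
\Lambda^s(V_1\otimes W)\otimes S^{P-s}V_1\otimes K_{m-P,\,n-s}(V_2,W)\,[s],
\qquad 0\le s\le P .
\]
By minimality, $K_{m-P,n-s}$ has homology only in degrees at least $i-P+1$.

Now $\Ext^*(-,\mathrm{Id}^{(l)})$ vanishes on a tensor product of two functors of
positive degree. On $\Lambda^P$ it is concentrated in degree $P-1$, and on $S^P$
in degree $2P-2$ (see~\cite[Theorem~2.13 and \S4]{fs}). So the subquotient with
$s=0$ admits non-zero morphisms to the target only for shifts at least
$(i-P+1)+(2P-2)>i$. The others admit them only for shifts at least
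$1+(i-P+1)+(P-1)>i$. This is a contradiction.
\end{proof}

\begin{theorem}\label{everyprime}
Let $p$ be any prime and $t\ge2$. Put $\delta=(t-1)^2(e-1)+1$, and consider a
generic matrix with at least $e\delta+t-2$ rows and at least as many columns.
Then some Betti number of $S/I_t$ is larger in characteristic $p$ than in
characteristic zero. In particular, $S/I_t$ has no minimal free resolution over
$\Z_{(p)}$.
\end{theorem}
\begin{proof}
Let $Y$ be the generic matrix with $t-2$ fewer rows and columns, and put
$i=f(\delta,\delta)\le(e-1)\delta$. By Corollary~\ref{chesstorsion},
\[
\Tor_i^{\K[Y]}(\K[Y]/I_2(Y),\K)_{i+\delta}\ne0 .
\]
Let $\phi\colon S\to\K[Y]$ specialize the generic matrix to the block diagonal
matrix with blocks $1_{t-2}$ and $Y$. After inverting the leading minor of size
$t-2$, block elimination identifies $S$ with $\K[Y]\otimes A$ for some algebra
$A$. It identifies $I_t$ with $I_2(Y)\otimes A$, and $\phi$ with evaluation of $A$
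at a point. Hence base change along $\phi$ takes the minimal resolution of
$S/I_t$ to a free resolution of $\K[Y]/I_2(Y)$.

The minimal resolution is multigraded by the rows, with non-negative degrees.
The map $\phi$ respects the grading by total degree in the rows of $Y$. So the
$i$-th term has a generator of degree $i+\delta$ for this grading, and therefore
of ordinary degree $j\ge i+\delta$. Thus
\[
\Tor_i^S(S/I_t,\K)_j\ne0,\qquad (j-i)^2\ge\delta^2>(t-1)^2\,i .
\]
In characteristic zero, $\Tor_i$ lives only in the degrees $i+(t-1)b$ with
$b^2\le i$ (see~\cite{lascoux} and~\cite[\S6.1]{weyman}). So this graded Betti
number is zero in characteristic zero. Since $S/I_t$ is free over $\Z$, no graded
Betti number is smaller in characteristic $p$. The result follows.
\end{proof}

\section{The matching complex}\label{matchings}

In this section $p=2r+1$ is an odd prime, $\K=\F_p$, and $q=1$. Let $C_n$ be the
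chain complex of $M_n$, and let $H^\delta_n=H_{(n-\delta)/2}(C_n)$. Thus $\delta$
counts the unmatched vertices. Define
\[
N(\delta)=\begin{cases}\delta^2,&\delta\le r+1,\\
p\delta-r(r+1),&\delta\ge r+1.\end{cases}
\]
Then $N(\delta+1)-N(\delta)=2\min(\delta,r)+1$.

\begin{proposition}\label{matchseq}
The element $z_n$ kills $H^\delta_n$. For $j\ne0$ we have
$E_jH^\delta_n\cong F_{-j}H^\delta_{n-2}$, and there is an exact sequence
\begin{equation}\label{seq3}
F_0H^{\delta-2}_{n-2}\to H^{\delta-1}_{n-1}\to E_0H^\delta_n\to F_0H^\delta_{n-2}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\eta$ send a matching to the sum of all ways of adding an edge. Then
$\partial\eta+\eta\partial$ is the sum $z_n$ of all transpositions~\cite{dw}.
Indeed, its diagonal terms correspond to the transpositions fixing the matching,
and its other terms to those exchanging a matched and an unmatched vertex. The
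transpositions between two different edges cancel in pairs.

Separating the matchings according to whether $n$ is matched, we get
\[
0\to C_{n-1}\to EC_n\xrightarrow{\ \pi\ }FC_{n-2}[1]\to0 .
\]
On the homology of the three terms, $z_{n-1}$ acts as $0$, as $-x_n$, and as the
endomorphism $x_{n-1}$ of $F$. Take its generalized eigenspaces.
\end{proof}

\begin{proposition}\label{matchlower}
If $n<N(\delta)$, then $H^\delta_n=0$.
\end{proposition}
\begin{proof}
We use induction on $\delta$. Let $\delta\ge1$, let $n$ be minimal with
$H^\delta_n\ne0$, and put $u=\min(\delta-1,r)$. Then $E_jH^\delta_n=0$ for $j\ne0$,
and $E_0H^\delta_n$ is a non-zero quotient of $H^{\delta-1}_{n-1}$. So
$n>N(\delta-1)\ge u^2$, which suffices if $u=0$.

If $u\ge1$, Proposition~\ref{serre} shows that $E_u\cdots E_1$ or
$E_{-u}\cdots E_{-1}$ does not kill $H^{\delta-1}_{n-1}$. By
Proposition~\ref{matchseq} and (B1),
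\begin{equation}\label{chain}
E_{\pm u}\cdots E_{\pm1}H^{\delta-1}_{n-1}\cong
F_{\mp1}\cdots F_{\mp u}H^{\delta-1}_{n-1-2u}.
\end{equation}
Hence $n-1-2u\ge N(\delta-1)$, that is, $n\ge N(\delta)$.
\end{proof}

To construct classes we use $a$-admissible partitions with $a=r+1$. Note that
$-a\equiv r$ and $-r\equiv r+1$. The following is the only step in which the
induced module is not simple.

\begin{proposition}\label{crossing}
Let $\delta\ge r$ and $n=N(\delta)$. Suppose that $D=D(\lambda)$ is a quotient of
$H^\delta_n$ and that the beads of $\lambda$ lie on the runners $0,\dots,r$.
Suppose also that $\lambda=(r^r)$ if $\delta=r$, and that $\lambda_a\ge2$ if
$\delta>r$. Then $Z'=\tilde f_r\tilde f_{r+1}D$ is a quotient of $H^\delta_{n+2}$.
\end{proposition}
\begin{proof}
Write $M=H^\delta_n$, $M'=H^\delta_{n+2}$ and $Z=F_{r+1}D$. By Remark~\ref{beads},
$\varepsilon_j(D)=0$ and $\varphi_j(D)=1$ for $j=r,r+1$. Also
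$\varepsilon_r(Z)=0$ and $\varphi_r(Z)=2$.

Taking the coefficient of the edge $\{n+1,n+2\}$ gives a map $E^2M'\to M$. It is
the composite of $E\pi$ with the counit $EFM\to M$. Let $\theta$ be its composite
with $M\to D$. Then $\theta s=\theta$ for the transposition $s=(n+1,n+2)$.

For $j=r,r+1$, let $\theta_j$ be the component of $\theta$ on
$E_jE_{-j}M'\cong E_jF_jM$. It factors through $E_jF_jD\cong D$ and is non-zero.
As $F_jD$ is simple, $\theta_j$ is an eigenvector for $(x_{n+1},x_{n+2})$ with
eigenvalues $(j,-j)$. The relation $x_{n+2}s=sx_{n+1}+1$ gives
\[
\theta_rs=\theta_r+\theta',\qquad\theta_{r+1}s=-\theta_{r+1}+\theta'',
\]
where $\theta'$ has eigenvalues $(r+1,r)$ and $\theta''$ has eigenvalues
$(r,r+1)$. Since $\theta_r+\theta_{r+1}$ is fixed by $s$, we get $\theta''=0$.

Thus $\theta_{r+1}$ is a map onto $D\boxtimes L$, where $L$ is the
one-dimensional module with word $(r+1,r)$ for the degenerate affine Hecke
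algebra of rank two. Let $Q\ne0$ be the quotient of $M'$ by its largest submodule
contained in $\ker\theta_{r+1}$. By adjunction $Q$ embeds in $F_rZ$. It also
embeds in the module coinduced from $D\boxtimes L$ over the degenerate affine
Hecke algebra. By the shuffle lemma~\cite[\S3.7 and \S5.3]{kbook}, every word of
$Q$ is a shuffle of a word of $D$ with $(r+1,r)$.

We show that every composition factor $U$ of $Q$ is $Z'$. The words of $D$ end in
$0$, so those of $U$ end in $0$ or $r$. If $E_rU\ne0$, then $U\cong Z'$, because
$E_rF_rZ\cong Z\oplus Z$. Suppose then that $E_jU=0$ for all $j\ne0$. By
Proposition~\ref{serre}, $U$ has a word ending in $(-r,\dots,-1,0)$ or in
$(r,\dots,1,0)$. The first ending does not contain $r$, so all its letters would
come from $D$. This is impossible, as Remark~\ref{beads} gives
$E_{-r}\cdots E_0D=0$. Hence
\begin{equation}\label{ending}
E_r\cdots E_1E_0U\ne0 .
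\end{equation}

Let $\delta=r$. As $E_1M=0$, the functor $E_r\cdots E_1$ kills $F_0M$. So by
\eqref{seq3} and \eqref{chain}, the module \eqref{ending} is a subquotient of
$F_{-1}\cdots F_{-r}H^{r-1}_{(r-1)^2}$. Counting residues, we see that only the
block of the square with side $r-1$ can contribute. This square is a $p$-core
without an addable node of residue $-r$, so we have a contradiction.

Let $\delta>r$, and put $D_2=E_{r-1}\cdots E_0D$. Its beads lie on the runners
$0,\dots,r-2$, $r$ and $2r$, and none of them is the integer $-a$. By
\eqref{ending},
\[
0\ne E_{r-1}\cdots E_0Q\subset Y:=F_rF_{r+1}D_2 .
\]
If $r=1$ then $F_{r+1}D_2=0$, which is absurd. If $r\ge2$, Remark~\ref{beads}
shows that $Y$ is simple. It also shows that $E_{r+1}Y\cong F_rD_2\ne0$, since
$\varphi_r(D_2)=\varepsilon_r(D_2)=1$. So $Q$ has a word ending in
$(r+1,r-1,\dots,0)$. This ending does not contain $r$, so it comes from $D$, and
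$E_{r+1}D_2\ne0$. But runner $r+1$ of $D_2$ is empty, which is again a
contradiction.
\end{proof}

\begin{theorem}\label{matching}
Let $p=2r+1$ be an odd prime and $\delta\ge0$. The least $n$ such that
$H_{(n-\delta)/2}(M_n;\F_p)\ne0$ is $N(\delta)$. If $\delta\ge r+2$ and
$n=N(\delta)$, then $H_{(n-\delta)/2}(M_n;\Z)$ has an element of order $p$. In
particular this happens for $n=(p^2+6p+1)/4$.
\end{theorem}
\begin{proof}
We construct a quotient $D(\lambda)$ of $H^\delta_{N(\delta)}$ by induction on
$\delta$. For $\delta\le r+1$ the partition $\lambda$ will be the square
$(\delta^\delta)$. For $\delta\ge r$ its beads will lie on the runners
$0,\dots,r$. Each step only adds nodes, so $\lambda_a\ge r+1\ge2$ for
$\delta>r$. We begin with the empty partition.

Given $\lambda$, apply $\tilde f_j\tilde f_{-j}$ successively for
$j=\min(\delta,r),\dots,1$. Each operator moves a bead to an empty runner. We
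claim that each pair turns a quotient $D$ of $H^\delta_n$ into a quotient of
$H^\delta_{n+2}$. For $j=r$ this is Proposition~\ref{crossing}. For $j<r$ the
module $F_jF_{-j}D$ is simple, and
\[
\Hom(H^\delta_{n+2},F_jF_{-j}D)\cong\Hom(F_{-j}H^\delta_n,F_{-j}D)\ne0 .
\]
We arrive at a quotient $D$ of $H^\delta_{n-1}$, where $n=N(\delta+1)$, with
runner $-1$ occupied and runner $0$ empty. Then $E_0D=0$ and $F_0D$ is simple.
Since $H^{\delta+1}_{n-2}=0$ by Proposition~\ref{matchlower}, the sequence
\eqref{seq3} shows that $D$ is a quotient of $E_0H^{\delta+1}_n$. So $F_0D$ is a
quotient of $H^{\delta+1}_n$, and it has the stated form. With
Proposition~\ref{matchlower} this proves the first assertion.

Let $\delta\ge r+2$ and $n=N(\delta)$. Then $n<\delta^2$. By Bouc's
theorem~\cite{bouc}, $H_{(n-\delta)/2}(M_n;\Q)$ is the sum of the Specht modules
of the self-conjugate partitions of $n$ with $\delta$ diagonal nodes, so it is
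zero. The homology modulo $p$ in the preceding degree is $H^{\delta+2}_n=0$.
Hence the universal coefficient theorem gives an element of order $p$ in degree
$(n-\delta)/2$. Finally, $N(r+2)=(p^2+6p+1)/4$.
\end{proof}

\begin{remark}
In characteristic $2$ we have shown only that the row $\delta$ of the Betti table
of $S/I_2$ begins no later than column $3\delta-2$, for large matrices. We do not
know if this is exact, nor whether any matching complex has $2$-torsion.
\end{remark}

\end{document}
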